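# Sharp Bounds for Spherical Functions and Mixing of Random Walks as the Rank Goes to Infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that on the compact classical symmetric spaces of large rank the first spherical function controls all the others, with the exact exponent. For the groups $SU(N)$, $Spin(N)$ and $Sp(N/2)$ we obtain the optimal character bound $|\chi(g)|\le\chi(1)^{\max(\log_N|\operatorname{tr}g|,\ 1/2+o(1))}$. We deduce that the total variation distance of an isotropic random walk from equilibrium is asymptotically that of a Gaussian shift. On the groups this holds for every conjugacy class from the third step on.

**Contents.** 1. Introduction. 2. The matrix model and the binomial formula. 3. Two uniform bounds. 4. The exact exponent. 5. Random walks. 6. The classical groups.

## 1. Introduction

In this paper we estimate the spherical functions of the compact classical symmetric spaces uniformly in the point, the highest weight and the rank. We then use the estimates to compute how far an isotropic random walk is from the uniform distribution.

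The motivation comes from the cutoff phenomenon, discovered by Diaconis and Shahshahani [DS]. For symmetric groups and finite classical groups, exponential character bounds were obtained by Larsen–Shalev [LS] and Larsen–Tiep [LT]. For permutations with a positive proportion of fixed points, Olesker-Taylor, Teyssier and Thévenin [OTT] found the exact exponent, and Teyssier [T3] found the limit profile.

On compact Lie groups, cutoff was proved for plane rotations and reflections by Rosenthal [R], Porod [P] and Hough–Jiang [HJ]. Méliot [Mé] proved it for Brownian motion on symmetric spaces, and Teyssier [T2] asked for the corresponding profiles. Avni, Glazer and Larsen [AGL] bounded the characters of very large degree. The closest work is the recent preprint [CE]. For the compact classical groups it gives a character bound in terms of the trace, asymptotically sharp for traces above $N^{1-\alpha}$, and it deduces cutoff for conjugacy class walks.

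We address three questions that, to our knowledge, remained open: the optimal exponent for all values of the trace, the limit profile, and general isotropic walks on symmetric spaces that are not groups.

Our starting point is the idea of Okounkov and Olshanski [OO2]. They expand a spherical function by the binomial formula, whose coefficients are stable in the rank, and read off its asymptotics from the top terms. In [OO2] the diagram grows and only finitely many variables move. We fix the diagram and let all the variables move. The formula then shows that a spherical function is close to a power of the first one, with an error proportional to the size of the step. This error is small enough to be summed over all the steps of a walk, and so it determines the profile. Large diagrams require separate arguments.

### 1A. Spaces and spherical functions

Throughout, $X=G/K$ is one of the following spaces, with base point $o$.

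**Table I**

- Type $A$: $SU(n)/SO(n)$, $SU(n)$, $SU(2n)/Sp(n)$.
- Type $BC$: $Sp(n)/U(n)$, $SO(2\tilde n)/U(\tilde n)$, $Spin(\tilde n)$, $Sp(n)$, and the oriented real, complex and quaternionic Grassmannians of $n$-planes in dimension $n+n'$.

Here $\tilde n\in\{2n,2n+1\}$ and $n\le n'\le Mn$, with $M$ fixed. The number $n$ is always large. Constants $c,C>0$ depend only on $M$ and on parameters declared fixed.

Write $L^2(X)=\bigoplus\mathcal V_\lambda$. Let $d_\lambda=\dim\mathcal V_\lambda$, and let $\Phi_\lambda\in\mathcal V_\lambda$ be the spherical function, so that $\Phi_\lambda(o)=1$ and $\|\Phi_\lambda\|_2^2=1/d_\lambda$. For the one-box diagram put $\phi=\Phi_{(1)}$ and $d=d_{(1)}\asymp n^2$. Define $\tau(x)$ and $\gamma(x)$ by
$$\tau(x)=|\phi(x)|=d^{-\gamma(x)}.$$
If $X$ is a group with defining representation of dimension $N$, then $\Phi_\lambda=\chi_\lambda/\chi_\lambda(1)$, $d_\lambda=\chi_\lambda(1)^2$ and $\phi(g)=\operatorname{tr}g/N$.

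### 1B. Statement of the main results

**Theorem 1.1.** *There is $\varepsilon\in(0,\frac14)$ such that for large $n$, all $\lambda$ and all $x\in X$,*
$$|\Phi_\lambda(x)|\le d_\lambda^{-\min(\gamma(x),\,\varepsilon)}.$$

There is no error term. If $\gamma(x)\le\varepsilon$, equality holds for $\lambda=(1)$.

**Theorem 1.2.** *For $SU(N)$, $Spin(N)$ and $Sp(N/2)$, any $\varepsilon<\frac14$ may be taken. That is, for $\eta>0$ and $N\ge N_0(\eta)$, every irreducible character and every element satisfy*
$$|\chi(g)|\le\chi(1)^{\max(\log_N|\operatorname{tr}g|,\ \frac12+\eta)}.$$

The number $\frac12$ cannot be lowered. If $g^2=\pm1$ and $\operatorname{tr}g=O(1)$, then the character with diagram $(2)$ has modulus $\sim N/2$ at $g$ and degree $\sim N^2/2$. We do not determine the best $\varepsilon$ for the other spaces.

A walk with *steps* $x_i=g_io$, $1\le i\le t$, ends at $k_1g_1\cdots k_tg_t\,o$. Here the $k_i$ are Haar distributed in $K$, independent of each other and of the steps. Let $\mu$ be the law of the endpoint, let $\mu_\infty$ be the uniform measure, and put
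$$\xi=\sqrt d\;\phi(x_1)\cdots\phi(x_t).$$
Let $\zeta$ be an independent standard Gaussian variable, complex in type $A$ and real in type $BC$.

**Theorem 1.3.** *Take the $\varepsilon$ constructed for Theorem 1.1, or any $\varepsilon<\frac14$ if $X$ is a group. Let the steps have an arbitrary joint law with $\gamma(x_i)\le\varepsilon$ for all $i$. Then, uniformly in $t$ and in this law,*
$$\|\mu-\mu_\infty\|_{TV}=\|\operatorname{Law}(\zeta+\xi)-\operatorname{Law}(\zeta)\|_{TV}+o(1),\qquad n\to\infty.$$

**Corollary 1.4.** *Let all the steps be equal to $x$. There is a constant $t_0$ such that, uniformly in $x\in X$ and $t\ge t_0$,*
$$\|\mu-\mu_\infty\|_{TV}=\operatorname{erf}\big(c_0\sqrt d\;\tau(x)^t\big)+o(1),$$
*where $c_0=1/2$ in type $A$ and $c_0=1/\sqrt8$ in type $BC$. For the groups one may take $t_0=3$.*

Thus there is cutoff at time $1/(2\gamma(x))$ whenever this time tends to infinity. The value $t_0=2$ fails, because a product of two involutions in $SU(N)$ has symmetric spectrum and hence a singular law.

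### 1C. Other results

Proposition 2.2 gives the factorization of spherical functions with a fixed diagram. Propositions 3.1 and 3.3 give bounds that depend on the shape of the diagram. Remark 5.3 gives the total variation profile of Brownian motion, which answers the question of [T2] for the spaces of Table I. The main additional ingredient in Theorem 1.2 is a log-concavity property of products of conjugacy classes, see §6B.

## 2. The matrix model and the binomial formula

### 2A. The matrix model

The facts in this subsection are standard [H, Ch. IV–V] or are read off from the usual matrix realizations.

Let $\sigma$ be the involution of $G$ and let $\pi:G\to U(N)$ be the defining representation. If $X$ is a group, then $G=X\times X$ and $\pi$ is defined on the first factor. To the point $x=go$ we attach the matrix $\pi(g\sigma(g)^{-1})$, also denoted by $x$. The group $K$ acts on these matrices by conjugation. We regard $\mathfrak k$ as a subalgebra of $\mathfrak u(N)$ and write $\|\cdot\|$ for the Hilbert–Schmidt norm.

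A Cartan subspace splits $\mathbb C^N$ into weight spaces $V_a$ with weights $e_a$. In type $A$ we have $a=1,\dots,n$. In type $BC$ we have $|a|\le n$, $e_{-a}=-e_a$ and $e_0=0$. All $V_a$ with $a\ne0$ have the same dimension $\varkappa\in\{1,2\}$. Let $\Pi_a$ be the projection onto $V_a$, taken to be zero if $V_a$ is absent, and put $\widetilde\Pi_a=\Pi_a+\Pi_{-a}$. Every $x$ is $K$-conjugate to a matrix acting on $V_a$ by a scalar $z_a$, with $z_{-a}=z_a^{-1}$ and $z_0=1$.

In type $A$, a label $\lambda$ is a nonincreasing integer vector modulo constants. We normalize it by $\lambda_{\lfloor n/2\rfloor+1}=0$, so that it is a pair of partitions $(\lambda^+,\lambda^-)$. In type $BC$, a label is a partition, and we put $\lambda^+=\lambda$, $\lambda^-=\varnothing$. For spin groups and real Grassmannians the parts may also be all half-integral. For the root system $D_n$ the part $\lambda_n$ may be negative, but replacing $e_n$ by $-e_n$ we may assume $\lambda_n\ge0$.

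Write $\lambda=\sum_im_i(1^i)$. We call $(1^i)$ a *column* of *height* $j_i$, where $j_i=i$ in type $BC$ and $j_i=\min(i,n-i)$ in type $A$. Put
$$\bar\lambda_a=\sum_{i:\,j_i\ge a}m_i,\qquad|\lambda|=\sum_a\bar\lambda_a,\qquad D(\lambda)=n\sum_a\log\Big(1+\frac{\bar\lambda_a}n\Big).$$
The *bidegree* of $\lambda$ is $\mathbf m=(m_+,m_-)=(|\lambda^+|,|\lambda^-|)$. We write $m=m_++m_-$, $\mathbf m!=m_+!\,m_-!$ and $\phi^{\mathbf m}=\phi^{m_+}\bar\phi^{m_-}$.

Fix $x$, let $y=k^{-1}xk$, and let $\mathbb E$ be the average over $k\in K$. We use five facts.

**(M1)** The extreme weight vectors $f_\lambda\in\mathcal V_\lambda$ with $f_\lambda(o)=1$ satisfy $f_{\lambda+\nu}=f_\lambda f_\nu$ and $\Phi_\lambda(x)=\mathbb Ef_\lambda(y)$. This is the compact form of Harish-Chandra's formula, see Clerc [Cl]. The function $f_{(1^i)}^\varkappa$ is the determinant of the corner on $V_1+\dots+V_i$. Complementary corners of a unitary matrix have determinants of equal modulus. Hence
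$$|f_{(1^i)}(y)|^\varkappa=|\det(\Pi y\Pi)|\le1,$$
where $\Pi=\Pi^{(i)}$ is a sum of $j_i$ of the projections $\Pi_1,\dots,\Pi_n$, and the determinant is taken on its range.

**(M2)** For $a\ne0$ we have $\Pi_ay\Pi_a=u_a\Pi_a$ with $u_a$ scalar. For $a>0$ the function $u_a$ is a $K$-translate of $f_{(1)}$, so $\mathbb Eu_a=\phi(x)$. In type $BC$ there is an operator exchanging each $V_a$ with $V_{-a}$ that is either unitary and conjugates $y$ to $y^{-1}$, or antiunitary and commutes with $y$. In particular $u_{-a}=\bar u_a$.

**(M3)** For nonzero $a,b$ with $|a|\ne|b|$, the root space of $e_a-e_b$ in $\mathfrak k$ contains an element $Y_{ab}=E-E^*$. Here $E$ maps $V_b$ onto $V_a$ and $V_{-a}$ onto $V_{-b}$ isometrically, and vanishes on the other weight spaces. The operator $B_{ab}=E+E^*$ has square $\widetilde\Pi_a+\widetilde\Pi_b$. The sign matrices $1-2B_{ab}^2$ lie in $\exp(\mathbb RY_{ab})\subset\pi(K)$. Conjugating by them shows that $\mathbb E\,\Pi_ay\Pi_b=0$ for distinct $a,b>0$.

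**(M4)** If $V_0\neq0$, the root space of $e_a$ in $\mathfrak k$ has dimension between $\dim V_0$ and $2\dim V_0$. For an orthonormal basis $\{Y\}$ of this space,
$$\sum_YY\widetilde\Pi_aY^*\ge\tfrac12\Pi_0.$$
Indeed, the sum is supported on $V_0$ and its trace is half the number of terms. It is scalar there because the centralizer of the Cartan subspace in $K$ is irreducible on $V_0$ (over $\mathbb R$ when $G$ is orthogonal).

**(M5)** Functions $F$ of $y$ satisfy $\operatorname{Ent}F^2\le\frac Cn\mathbb E|\nabla F|^2$, and hence $\operatorname{Var}F\le\frac Cn\mathbb E|\nabla F|^2$. Here $\nabla$ is the gradient on $K$. This is the logarithmic Sobolev inequality for the classical groups and their products [Me, Ch. 5].

We also need some bounds on dimensions. By (M1), $d_{\lambda+\nu}\le d_\lambda d_\nu$. Weyl's dimension formula gives $d_{\lambda+\nu}\ge d_\lambda$, gives $d_\lambda\asymp n^{2|\lambda|}$ for fixed $\lambda$, and gives
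$$\log d_\lambda\ge c\sum_{\alpha>0}\log\big(1+\langle\lambda,\alpha\rangle/n\big)\ge c\,D(\lambda).\tag{2.1}$$
For a partition $\lambda$, the function $f_\lambda^\varkappa$ is a matrix coefficient of the $U(N)$-module whose rows are those of $\lambda$, each repeated $\varkappa$ times. Embed this module in a product of symmetric powers or of exterior powers. For integral $\lambda$ this gives
$$\log d_\lambda\le C\sum_a\log\binom{N+\bar\lambda_a}{N},\qquad\log d_\lambda\le C\sum_im_i\,j_i\Big(1+\log\frac n{j_i}\Big).\tag{2.2}$$

### 2B. The binomial formula

Let $2\theta$ be the multiplicity of the root $e_1-e_2$. Let $P_\nu$ and $P^*_\nu$ be the Jack and shifted Jack polynomials with parameter $\theta$. Put $\widehat P_\nu=P_\nu/P_\nu(1^n)$ and $\binom\lambda\nu=P^*_\nu(\lambda)/P^*_\nu(\nu)$. The latter numbers do not depend on $n$.

In type $BC$, the function $\Phi_\lambda$ is a normalized Jacobi polynomial in $z$ with parameters $\theta,\mathsf a,\mathsf b$, where $-\frac12\le\mathsf b\le\mathsf a\le Cn$.

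**Proposition 2.1** ([OO1]; [OO2, Propositions 2.2 and 2.3, Remark 2.5]). *Let $\lambda$ be a partition with fewer than $n$ rows. In type $A$ we have $\Phi_\lambda=\widehat P_\lambda(z)$, and for any scalar $s$,*
$$\Phi_\lambda=\sum_{\nu\subseteq\lambda}\binom\lambda\nu s^{|\lambda|-|\nu|}\,\widehat P_\nu(z_1-s,\dots,z_n-s).\tag{2.3}$$
*In type $BC$, for any $\mathsf a,\mathsf b>-1$,*
$$\Phi_\lambda=\sum_{\nu\subseteq\lambda}\frac{I_\nu(\lambda;h)\,\widehat P_\nu(w)}{4^{|\nu|}P^*_\nu(\nu)\prod_i\big((n-i)\theta+\mathsf a+1\big)_{\nu_i}}.\tag{2.4}$$
*Here $w_a=z_a+z_a^{-1}-2$ and $h=\theta n+(\mathsf a+\mathsf b+1)/2$. The polynomial $I_\nu(\lambda;h)$ does not otherwise depend on $n$, and $I_\nu(\lambda;h)=P_\nu^*(\lambda)(2h)^{|\nu|}+O(h^{|\nu|-1})$.*

Taking all $z_a$ equal in (2.3) gives $\sum_{|\nu|=r}\binom\lambda\nu=\binom{|\lambda|}r$.

Let $p_r$ denote the power sums. In both types the top-degree part of $\Phi_\lambda$ is a nonzero multiple of $P_\lambda$, and every $P_\lambda$ of degree $m$ occurs in $p_1^m$. So $\mathcal V_\lambda$ lies in the span of products of $m$ elements of $\mathcal V_{(1)}$. Summing over partitions of $m$ with fewer than $n$ rows, we get
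$$\sum d_\lambda\le\binom{d+m-1}m.\tag{2.5}$$

A product of spherical functions is positive definite, so it is a convex combination of spherical functions. For fixed factors of total bidegree $\mathbf m$, each label that occurs has bidegree $\mathbf m$ or has size less than $m$. In type $A$, the decomposition of mixed tensors shows that only the bidegrees $(m_+-i,m_--i)$ occur.

### 2C. Factorization

**Proposition 2.2.** *For fixed $\lambda$ of bidegree $\mathbf m$, uniformly on $X$,*
$$\Phi_\lambda=\phi^{\mathbf m}+O\big((1-\tau)/n\big).$$

*Proof. Step 1: type $A$ with $\lambda^-=\varnothing$.* Take $s=\phi=p_1(z)/n$ in (2.3). Then $p_1(z-s)=0$, and $|p_r(z-s)|\le2^{r-2}n(1-\tau^2)$ for $r\ge2$. So the term with $|\nu|=1$ vanishes. Since $P_\nu(1^n)\asymp n^{|\nu|}$, a term with $|\nu|\ge2$ is $O((1-\tau)n^{-|\nu|/2})$.

*Step 2: type $A$ in general.* Write
$$\Phi_{\lambda^+}\overline{\Phi_{\lambda^-}}=c_\lambda\Phi_\lambda+\sum_{|\nu|\le m-2}c_\nu\Phi_\nu.$$
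The left side has the same $L^2$ norm as $\Phi_{\lambda^+}\Phi_{\lambda^-}$. This norm is $O(n^{-m})$, because only labels of size $m$ occur in the latter product. Hence $c_\nu=O(n^{-2})$. By induction on $m$, each $\Phi_\nu$ in the sum equals $\phi^{\mathbf m}+O(1-\tau)$. The claim now follows from Step 1.

*Step 3: type $BC$ with $\phi\ge0$.* Put $\bar w=p_1(w)/n$ and $\Omega=h/(2\theta n+2\mathsf a)\asymp1$. Since $-4\le w_a\le0$, we have $|p_r(w)|\le4^{r-1}n|\bar w|$. Therefore $\widehat P_\nu(w)=\bar w^{|\nu|}+O(|\bar w|/n)$. For $\nu\neq\varnothing$ the coefficient of $\widehat P_\nu$ in (2.4) is $\binom\lambda\nu\Omega^{|\nu|}+O(1/n)$. Summing, we get
$$\Phi_\lambda=(1+\Omega\bar w)^m+O(|\bar w|/n).$$
Comparison with the case $m=1$ gives $|\bar w|\asymp1-\phi$ and $\Phi_\lambda=\phi^m+O((1-\phi)/n)$.

*Step 4: type $BC$ with $\phi<0$.* Let a prime denote the exchange of $\mathsf a$ and $\mathsf b$. Step 3 applies to the primed polynomials as well. By the symmetry of the Jacobi weight, $\Phi_\lambda(z)=r_\lambda\Phi'_\lambda(-z)$, and the top term of (2.4) gives
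$$r_\lambda=(-1)^m\prod_i\frac{((n-i)\theta+\mathsf b+1)_{\lambda_i}}{((n-i)\theta+\mathsf a+1)_{\lambda_i}}=r_{(1)}^m+O\Big(\frac{1-|r_{(1)}|}n\Big).$$
Now $\tau=|r_{(1)}|\,\phi'(-z)$, and both factors lie in $(0,1]$. So both errors are $O((1-\tau)/n)$. ∎

## 3. Two uniform bounds

### 3A. A bound for all diagrams

**Proposition 3.1.** *For all $\lambda$ and $x$, we have $|\Phi_\lambda(x)|\le\exp\big(-c(1-\tau)D(\lambda)\big)$.*

Put $A_i=\Pi^{(i)}$ in type $A$ and $A_i=\sum_{a=1}^i(\Pi_a-\Pi_{-a})$ in type $BC$. Consider the functions $R_i=\|[y,A_i]\|^2$ on $K$, and let $\Delta$ be the Laplacian of $K$.

**Lemma 3.2.** *At every point of $K$ and for all $i,l$:*

(i) $|\langle\nabla R_i,\nabla R_l\rangle|\le CR_l$;

(ii) $\Delta R_i\ge c\,j_i\,n(1-\tau)-CnR_i$.

*Proof.* (i) The derivative of $R_i$ along $Y\in\mathfrak k$ is $-2\operatorname{tr}(Y[A_i,S_i])$, where $S_i=yA_iy^*+y^*A_iy$. The gradient of $R_l$ lies in the root spaces that do not commute with $A_l$. The nonzero eigenvalues of $\operatorname{ad}A_l$ have modulus at least 1. Hence the component of $\nabla R_i$ in these root spaces has norm at most
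$$2\|[A_l,[A_i,S_i]]\|=2\|[A_i,[A_l,S_i]]\|\le16\sqrt{R_l}.$$
This includes the case $i=l$, and (i) follows.

(ii) We drop the index $i$. Renumbering in type $A$, we may assume that $\Pi=\Pi_1+\dots+\Pi_j$. Let $Y$ run over an orthonormal basis of $\mathfrak k$ and put $\Sigma=\sum_Y\|[y,[Y,A]]\|^2$. The isotropy representation is irreducible, so $\sum_Y[Y,[Y,A]]$ is a multiple of $A$ modulo scalars. The factor lies in $[-2N,0]$. Thus $\Delta R\ge2\Sigma-4NR$, and it suffices to prove that
$$jn(1-\tau)\le C(\Sigma+nR).\tag{3.1}$$

*Step 1.* Let $1\le a\le j$, and let $b$ be a nonzero index outside $\{1,\dots,j,-a\}$. For each $a$ there are at least $n/2$ such $b$. The commutator $[A,Y_{ab}]$ equals $B_{ab}$ or $2B_{ab}$, so $\sum_{a,b}\|[y,B_{ab}]\|^2\le C\Sigma$.

Take a unit vector $v\in V_a$, and put $B=B_{ab}$ and $v'=(y-u_a)v$. By (M2), $v'\perp V_a$. We have
$$[y,B]v=(y-u_a)Bv-Bv',\qquad(1-B^2)[y,B]Bv=(1-B^2)v'.$$
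Consequently,
$$2-2\operatorname{Re}u_a\bar u_b=\|(y-u_a)Bv\|^2+\|v'\|^2\le3\|[y,B]\|^2+3\|\Pi_{-a}v'\|^2+3\|\widetilde\Pi_bv'\|^2.$$
Sum over $b$. The last terms add up to at most $6\|v'\|^2$, while each term on the left is at least $\|v'\|^2$, so they are absorbed. Moreover, $\sum_a\|\Pi_{-a}v'\|^2\le R$. Hence
$$T:=\sum_{a,b}(1-\operatorname{Re}u_a\bar u_b)\le C(\Sigma+nR).$$

*Step 2.* Put $s_a=u_a$ in type $A$, $s_a=\operatorname{Re}u_a$ in type $BC$, and $j'=\min(j,\lfloor n/2\rfloor)$. We claim that
$$T\ge\sum_{1\le a\le j'<b\le n}(1-\operatorname{Re}s_a\bar s_b).\tag{3.2}$$
In type $A$ this is an equality. In type $BC$, with $t_a=\operatorname{Im}u_a$ and all indices positive,
$$T=2\sum_{a\le j<b}(1-s_as_b)+\sum_{a\ne b\le j}(1-s_as_b+t_at_b).$$
The second sum is nonnegative, which settles the case $j\le n/2$. For larger $j$ we use
$$-\sum_{a\ne b\le j}t_at_b\le\sum_{a\le j}(1-s_a^2)\le\frac1{j-1}\sum_{a\ne b\le j}(1-s_as_b).$$
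This proves (3.2).

The right side of (3.2) equals $j'(n-j')(1-\operatorname{Re}s'\overline{s''})$, where $s'$ and $s''$ are the averages of $s_a$ over $a\le j'$ and $a>j'$. Write $s''=|s''|z$ with $|z|=1$, and with $z$ real in type $BC$. Both $1-\operatorname{Re}s'\bar z$ and $1-\operatorname{Re}s''\bar z$ are at most $2(1-\operatorname{Re}s'\overline{s''})$. Since $\|(y-z)\widetilde\Pi_a\|^2\le8(1-\operatorname{Re}s_a\bar z)$, we get
$$j\,\|(y-z)(1-\Pi_0)\|^2+n\sum_{a\le j'}\|(y-z)\widetilde\Pi_a\|^2\le CT.\tag{3.3}$$

*Step 3.* For $a\le j'$ and $Y$ as in (M4), we have $[Y,A]\widetilde\Pi_a=YA\widetilde\Pi_a$. Therefore
$$\tfrac12\|(y-z)\Pi_0\|^2\le\sum_Y\|(y-z)[Y,A]\widetilde\Pi_a\|^2\le2\sum_Y\|[y,[Y,A]]\|^2+Cn\|(y-z)\widetilde\Pi_a\|^2.$$
Summing over $a\le j'$ and using (3.3), we obtain $j\|y-z\|^2\le C(\Sigma+nR)$. For a fixed number $z$, the norm $\|y-z\|$ does not depend on $k$. Averaging over $k$ and using (M2) gives $\|y-z\|^2\ge2n(1-\operatorname{Re}\bar z\phi)\ge2n(1-\tau)$. This proves (3.1). ∎

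*Proof of Proposition 3.1.* Since $y$ is unitary, $|\det\Pi y\Pi|^2\le\exp(-\frac12\|[y,\Pi]\|^2)$. By (M2), $R_i\le4\|[y,\Pi^{(i)}]\|^2$. So (M1) gives $|\Phi_\lambda(x)|\le\mathbb Ee^{-Q}$, where $Q=\frac1{32}\sum m_iR_i$.

Let $\mathbb E_s$ be the expectation with density proportional to $e^{-sQ}$. Integration by parts gives $\mathbb E_s\Delta R_i=s\,\mathbb E_s\langle\nabla R_i,\nabla Q\rangle$. By Lemma 3.2,
$$j_i\,n(1-\tau)\le C\big(s\,\mathbb E_sQ+n\,\mathbb E_sR_i\big).$$
Choose weights $0\le\omega_i\le sm_i/n$ with $\sum\omega_i\le1$, filling the highest columns first. Then $\sum\omega_ij_i=\sum_a\min(1,s\bar\lambda_a/n)$. Summing the inequalities with these weights gives
$$-\frac d{ds}\log\mathbb Ee^{-sQ}=\mathbb E_sQ\ge c\,n(1-\tau)\sum_a\frac{\bar\lambda_a}{n+s\bar\lambda_a}.$$
Now integrate over $0\le s\le1$. ∎

### 3B. A bound with the sharp rate

**Proposition 3.3.** *Let $\kappa$ be any subcollection of the whole columns of $\lambda$, with $m$ boxes in total. To a column of height $j$ assign $\eta=\min(1,C_0(j+m/j)/n)$, where $C_0$ is a large constant. Then*
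$$|\Phi_\lambda(x)|\le\prod_{\text{columns of }\kappa}\big(\eta+(1-\eta)\tau^2\big)^{j/2}.$$

*Proof.* For a column of height $j$, put $\alpha=\|\Pi y\Pi\|^2/(\varkappa j)\in[0,1]$. By the inequality of the means, this column contributes a factor at most $\alpha^{j/2}$ to $|f_\lambda|$. Hölder's inequality with weights $j/m$ gives $|\Phi_\lambda(x)|\le\prod\|\alpha\|_{L^m}^{j/2}$.

By (M2) and (M3), $\mathbb E\,\Pi y\Pi=\phi\,\Pi$. Let $z$ be the phase of $\phi$. For unit vectors $v,v'$ in the range of $\Pi$, (M5) gives
$$\operatorname{Var}\langle yv,v'\rangle\le\frac Cn\,\mathbb E\big(\|(y-z)v\|^2+\|(y-z)v'\|^2\big)=\frac{4C}n(1-\tau).$$
Thus $\tau^2\le\mathbb E\alpha\le\tau^2+C(1-\tau)j/n$.

For the higher moments we follow Aida and Stroock [AS]. The derivative of $\varkappa j\alpha$ along $Y$ is $\operatorname{tr}(Y[\Pi,y\Pi y^*+y^*\Pi y])$. Each of the two commutators has squared norm at most $2\varkappa j\min(\alpha,1-\alpha)$. Hence $|\nabla\alpha|^2\le C\alpha(1-\alpha)/j$. For $p\ge1$, (M5) gives
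$$\frac d{dp}\log\|\alpha\|_p=\frac{\operatorname{Ent}\alpha^p}{p^2\,\mathbb E\alpha^p}\le\frac C{nj}\Big(\frac{\mathbb E\alpha^{p-1}}{\mathbb E\alpha^p}-1\Big)\le\frac C{nj}\Big(\frac1{\|\alpha\|_p}-1\Big).$$
So $\frac d{dp}\|\alpha\|_p\le C(1-\tau^2)/(nj)$, and $\|\alpha\|_m\le\tau^2+(1-\tau^2)\eta$. ∎

## 4. The exact exponent

**Definition 4.1.** A number $\varepsilon\in(0,\frac14)$ is *admissible* if there are $\delta\in(0,1-4\varepsilon)$ and $\delta'>0$ such that, for large $n$,
$$|\Phi_\lambda(x)|\le d_\lambda^{-(1+\delta')\gamma}\quad\text{whenever }\ |\lambda|>n^\delta,\ \ 0\le\gamma\le\varepsilon,\ \ \tau(x)\le d^{-\gamma}.\tag{4.1}$$

We shall prove Theorems 1.1 and 1.3 for every admissible $\varepsilon$.

Put $L=\log d$, and assume $\tau\le d^{-\gamma}$ with $\gamma\le\varepsilon$. The function $\gamma\mapsto\log(\eta+(1-\eta)d^{-2\gamma})$ is convex and vanishes at 0. So Proposition 3.3 gives
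$$|\Phi_\lambda(x)|\le e^{-\gamma W},\qquad W=\sum_{\text{columns of }\kappa}\frac j{2\varepsilon}\log\frac1{\eta+(1-\eta)d^{-2\varepsilon}}.\tag{4.2}$$
If $|\lambda|\le n^\delta$ with $\delta<1-4\varepsilon$, we take all the columns. Then $\eta d^{2\varepsilon}\to0$, and
$$|\Phi_\lambda(x)|\le\exp\big(-\gamma|\lambda|(L-o(1))\big),\qquad|\lambda|\le n^\delta.\tag{4.3}$$

**Proposition 4.2.** *For each $\delta\in(0,1)$, the bound (4.1) holds with $\delta'=\delta/8$ and all sufficiently small $\varepsilon$. In particular, admissible numbers exist.*

*Proof.* Write $D=D(\lambda)$ and note that $D\ge n^\delta/2$. Let $\kappa$ consist of the $n$ highest whole columns of $\lambda$, or of all of them if there are fewer. Its size $m$ is at most $\min(2D,n^2)$.

Let $\kappa_1$ consist of the columns of $\kappa$ with $\eta\le2d^{-2\varepsilon}$, and let $m'$ be its size. Let $\kappa_2$ consist of the others, and put $\Theta=\sum_{\kappa_2}j\log(1/\eta)$. On $\kappa_2$ we have $\eta+(1-\eta)d^{-2\varepsilon}\le\eta(3-\eta)/2\le\sqrt\eta$. Hence
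$$W\ge m'(L-1/\varepsilon)+\Theta/(4\varepsilon).\tag{4.4}$$

We claim that, with $C$ independent of $\varepsilon$,
$$\log d_\lambda\le m'(L-\delta\log n)+C\Theta+CD.\tag{4.5}$$
Since $\log d_\lambda$ is subadditive, we may treat four groups of columns separately.

a) The whole columns outside $\kappa$ meet only rows with $\bar\lambda_a\ge n$. By (2.2) they contribute at most $CD$. A half column contributes at most $Cn$, and if it is present then $D\ge cn$.

b) By (2.5), $\kappa_1$ contributes at most $\log\binom{2d+m'}{m'}\le m'(L-\log m'+C)$. It remains to note that $m'\log(n^\delta/m')\le n^\delta\le2D$.

c) A column of $\kappa_2$ with $j>\sqrt m$ has $\log(n/j)\le\log(1/\eta)+C$. For these columns we use the second bound in (2.2).

d) Let $\nu_a\le n$ be the rows of the diagram formed by the remaining columns of $\kappa_2$. By (2.2) they contribute at most $Cm+C\sum\nu_a\log(n/\nu_a)$. Put $v_a=2\log^+(na/m)$. Then $\nu_a\log(n/\nu_a)\le\nu_av_a+ne^{-v_a}$ and $\sum ne^{-v_a}\le2m$. Finally, $\sum\nu_av_a$ is at most the sum of $jv_j$ over these columns, and $v_j\le2\log(1/\eta)+C$ because $j\le\sqrt m$.

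This proves (4.5).

By concavity, $1-\tau\ge1-d^{-\gamma}\ge\gamma/(2\varepsilon)$. So Proposition 3.1 gives $|\Phi_\lambda(x)|\le e^{-\gamma W'}$ with $W'=cD/\varepsilon$. For small $\varepsilon$ and large $n$, (4.4) and (4.5) yield
$$\log d_\lambda\le(1-\delta/4)W+C\varepsilon W'\le(1-\delta/8)\max(W,W').\qquad∎$$

*Proof of Theorem 1.1.* Let $\varepsilon$ be admissible and put $\gamma=\min(\gamma(x),\varepsilon)$. By (4.1), it is enough to treat $2\le m=|\lambda|\le n^\delta$. By (2.5), $\log d_\lambda\le m(L+o(1))-\log\mathbf m!$. Unless $\mathbf m=(1,1)$, we have $\mathbf m!\ge2^{m/3}$, and the result follows from (4.3).

If $\mathbf m=(1,1)$, then $|\phi|^2=d^{-1}+(1-d^{-1})\Phi_\lambda$. Hence $|\Phi_\lambda|\le\max(\tau^2,\frac1{d-1})\le d^{-2\gamma}\le d_\lambda^{-\gamma}$. ∎

## 5. Random walks

Fix an admissible $\varepsilon$. As in Teyssier's work on transpositions [T1], we discard the high modes and sum the low ones into orthogonal polynomials.

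Put $Z=\sqrt d\,\phi$. Let $H_{\mathbf m}(\zeta)=\zeta^{\mathbf m}+\dots$ be the real or complex Hermite polynomials. They satisfy $\mathbb E|H_{\mathbf m}(\zeta)|^2=\mathbf m!$. For nonrandom $\xi$, the density of $\operatorname{Law}(\zeta+\xi)$ with respect to $\operatorname{Law}(\zeta)$ is $\sum\xi^{\mathbf m}\overline{H_{\mathbf m}}/\mathbf m!$.

**Lemma 5.1.** *Under $\mu_\infty$, the moments of $Z$ converge to those of $\zeta$. For fixed $\mathbf m$, let $S_{\mathbf m}=d^{-m/2}\sum d_\lambda\Phi_\lambda$, summed over the labels of bidegree $\mathbf m$. Then*
$$\|S_{\mathbf m}-H_{\mathbf m}(Z)/\mathbf m!\|_2\to0.\tag{5.1}$$
*In the expansion $\phi^{\mathbf m}=\sum c_\nu\Phi_\nu$, we have $c_\nu=O(n^{|\nu|-m})$, and $c_\nu\ge c$ for all $\nu$ of bidegree $\mathbf m$.*

*Proof.* We use Stein's argument, cf. [F]. In the Hilbert–Schmidt metric, $X$ has Ricci curvature at least $cn$, and hence spectral gap at least $cn$. Thus $\Delta_XZ=-EZ$ with $E\ge cn$, and $\operatorname{tr}x$ and $\operatorname{tr}x^2$ have bounded variance.

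By Proposition 2.1, $Z$ is an affine function of $\operatorname{tr}x$ with bounded slope. Put $\Gamma_1=\nabla Z\cdot\nabla Z/E$ and $\Gamma_2=\nabla Z\cdot\nabla\bar Z/E$. Differentiating along a maximal flat, we see that they are combinations of
$$1,\qquad\operatorname{tr}(x^2)/N,\qquad(\operatorname{tr}x/N)^2,\qquad|\operatorname{tr}x/N|^2$$
with bounded coefficients. So they are bounded and concentrate at their means, which are $\int Z^2=\mathbb E\zeta^2$ and $\int|Z|^2=1$. For polynomials $p$ in $Z,\bar Z$, we have $\int Zp=\int(\Gamma_1\partial p+\Gamma_2\bar\partial p)$. Convergence of the moments follows by induction on the degree.

Next, $\sum c_\nu^2/d_\nu=\int|\phi|^{2m}=O(d^{-m})$, which gives the upper bound on $c_\nu$. Therefore
$$\langle H_{\mathbf m}(Z),S_{\mathbf m}\rangle=\sum_{|\nu|=m}c_\nu=1-O(1/n).$$
By (2.5), $\|S_{\mathbf m}\|_2^2\le(1+o(1))/\mathbf m!$, while $\|H_{\mathbf m}(Z)\|_2^2\to\mathbf m!$. Expanding the square gives (5.1). Comparing coefficients in (5.1) gives $c_\nu=\mathbf m!\,d_\nu/d^m+o(1)\ge c$. ∎

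**Lemma 5.2.** *For fixed $\lambda$ and $\tau\ge d^{-\varepsilon}$, we have $\Phi_\lambda=\phi^{\mathbf m}\big(1+O((1-\tau)n^{-c})\big)$.*

*Proof.* For $\tau\ge\frac12$ this is Proposition 2.2. Otherwise put $\omega=1/(n\tau^2)\le Cn^{4\varepsilon-1}$. Proposition 3.3 gives $|\Phi_\nu|\le\tau^{|\nu|}(1+C\omega)$ for $|\nu|\le m$. By Lemma 5.1,
$$\sum_{|\nu|=m}c_\nu\,\Phi_\nu/\phi^{\mathbf m}=1+O(\omega).$$
The weights $c_\nu$ are bounded below and sum to at most 1, and each ratio has modulus at most $1+C\omega$. So each ratio is $1+O(\sqrt\omega)$. ∎

*Proof of Theorem 1.3.* In Steps 1–3 the points $x_i$ are not random. Then $\hat\mu(\lambda):=\int\Phi_\lambda\,d\mu=\prod_i\Phi_\lambda(x_i)$, and $\mu$ has the expansion $\sum d_\lambda\hat\mu(\lambda)\overline{\Phi_\lambda}$.

*Step 1.* Since $\sum(1-\tau(x_i))\le\log(\sqrt d/|\xi|)$, Lemma 5.2 gives, for fixed $\lambda$,
$$|d^{m/2}\hat\mu(\lambda)-\xi^{\mathbf m}|\le|\xi|^m\big((\sqrt d/|\xi|)^{Cn^{-c}}-1\big)=o(1+|\xi|^m).\tag{5.2}$$

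*Step 2.* Put $\Gamma=\min\big(2,\,2\sum_i\min(\gamma(x_i),\varepsilon)\big)$, and suppose that $d^{1-\Gamma}$ is bounded. By (2.5) and (4.3),
$$\sum_{|\lambda|=m}d_\lambda|\hat\mu(\lambda)|^2\le\frac{(Cd^{1-\Gamma})^m}{m!},\qquad m\le n^\delta.\tag{5.3}$$
By (4.1) and (2.1),
$$\sum_{|\lambda|>n^\delta}d_\lambda|\hat\mu(\lambda)|^2\le\sum_{|\lambda|>n^\delta}d_\lambda^{-\delta'/2}\le e^{-cn^\delta}\sum_\lambda e^{-cD(\lambda)}\to0.\tag{5.4}$$
To see that the last sum is bounded, sum over the multiplicity of each part $r\in\frac12\mathbb N$. The result is at most $\prod_r(1-(1+r/n)^{-cn})^{-1}$, and $(1+r/n)^{-cn}\le(1+cr/2)^{-2}$. In type $A$, first use $2D(\lambda)\ge D(\lambda^+)+D(\lambda^-)$.

Fix $R\geq1$. By (5.1)–(5.4), if $|\xi|\le R$ then $\mu$ has a density $F$, and
$$\lim_{m_0\to\infty}\ \limsup_{n\to\infty}\ \sup_{|\xi|\le R}\ \Big\|F-\sum_{m\le m_0}\xi^{\mathbf m}\,\overline{H_{\mathbf m}(Z)}/\mathbf m!\Big\|_2=0.\tag{5.5}$$

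*Step 3.* Let $|\xi|>R$. We have $\int Z\,d\mu=\xi$. Expanding $|\phi|^2$ as in Lemma 5.1 and using (5.2), we find that the variance of $Z$ under $\mu$ is $O(|\xi|)+o(|\xi|^2)$. Hence $\mu(|Z|\le R/2)\le C/R+o(1)$, whereas $\mu_\infty(|Z|>R/2)\le4/R^2$.

*Step 4.* For random steps, split $\mu=\mu'+\mu''$ according to whether $|\xi|\le R$ or $|\xi|>R$. By Step 3,
$$\|\mu-\mu_\infty\|_{TV}=\|\mu'-\mu_\infty\|_{TV}+\tfrac12\,\mathbb P(|\xi|>R)+O(1/R)+o(1),$$
where $\|\cdot\|_{TV}$ is half the total mass of the variation. The same identity holds for the Gaussian laws. By (5.5), the densities of $\mu'$ and of its Gaussian counterpart are approximated by one polynomial with bounded coefficients, evaluated at $Z$ and at $\zeta$ respectively. By Lemma 5.1, the first terms in the two identities differ by $o(1)$. Now let $R\to\infty$. ∎

*Proof of Corollary 1.4.* Choose $t_0>1/(2\varepsilon)$. If $\gamma(x)\le\varepsilon$, apply Theorem 1.3. Otherwise $\xi\to0$ and $d^{1-\Gamma}\to0$, so the distance tends to 0 by (5.3) and (5.4). For the groups, $\varepsilon=\frac15$ is admissible by §6, which gives $t_0=3$. ∎

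**Remark 5.3.** Let $\Delta_X\Phi_\lambda=-E_\lambda\Phi_\lambda$. At distance $s$ from $o$, we have $\Phi_\lambda=1-s^2E_\lambda/(2\dim X)+O(s^3)$. Fix $n$, take $t\sim2T\dim X/s^2$ equal steps, and let $s\to0$. Then $\hat\mu(\lambda)\to e^{-TE_\lambda}$, and (5.5) passes to the limit by Fatou's lemma. Since the distance is monotone in $T$, Brownian motion with generator $\Delta_X$ has distance
$$\operatorname{erf}\big(c_0\sqrt d\,e^{-TE_{(1)}}\big)+o(1)$$
from equilibrium, uniformly in the time $T$.

## 6. The classical groups

In this section $X$ is a group. We prove that every $\varepsilon<\frac14$ is admissible, which implies Theorem 1.2.

Fix $0<\delta<1-4\varepsilon$. Proposition 4.2 gives (4.1) for $\gamma\le\varepsilon_0$, with some $\varepsilon_0>0$. So let $\varepsilon_0\le\gamma\le\varepsilon$, and put
$$\beta=1-2\gamma,\qquad\beta_1=\max\big(\tfrac12,\ \beta-(1-\beta)\delta/4\big),\qquad\Lambda=\log\chi_\lambda(1).$$
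The difference $\beta-\beta_1$ is bounded away from 0. It is therefore enough to show that
$$\log|\chi_\lambda(g)|\le(\beta_1+o(1))\,\Lambda\qquad\text{if }\ |\operatorname{tr}g|\le N^\beta,\ \ |\lambda|>n^\delta.\tag{6.1}$$
Passing to a subsequence, we assume that $\Lambda/N^2$ has a limit in $[0,\infty]$. There are three cases.

### 6A. The case $\Lambda/N^2\to\infty$

Let $u(s)=-\log|1-e^{is}|$, and let $\eta$ be small with $2\pi/\eta\in\mathbb Z$. Define $u_\eta$ on $[0,2\pi]$ to be $u$ on $[\eta,2\pi-\eta]$, continued by its tangent lines, and extend it periodically. For a torus element $h$ with vector of angles $\vartheta$, put
$$U(h)=\sum_{\alpha>0}u(\alpha(\vartheta)),\qquad U_\eta(h)=\sum_{\alpha>0}u_\eta(\alpha(\vartheta)).$$
Thus $e^{-U}$ is the modulus of the Weyl denominator. The next lemma develops the restriction argument of [AGL].

**Lemma 6.1.** *Let $qN$ be the largest number of eigenvalues of $h$ in an arc of length $2\eta$. Then*
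$$\log|\chi_\lambda(h)|\le(q+C/N)\Lambda+U_\eta(h)+CN^2q\log(e/q).$$

*Proof.* Cut the circle along a uniformly shifted grid of mesh $\eta$. In type $BC$, cut the upper half-circle in this way and reflect the cuts. All arcs have length at most $2\eta$. The roots joining eigenvalues in the same arc form the root system $\mathcal R'$ of a subgroup of full rank.

Two eigenvalues at distance $s\le\eta$ are separated with probability at most $s/\eta$, and $u(s)s/\eta\le u_\eta(s)+1$. So for some grid, the sum of $u(\alpha(\vartheta))$ over the positive roots outside $\mathcal R'$ is at most $U_\eta(h)+qN^2$. Grouping the Weyl numerator by cosets of the Weyl group of $\mathcal R'$, we get
$$|\chi_\lambda(h)|\le e^{U_\eta(h)+qN^2}\sum_w\ \prod_{\alpha\in\mathcal R'_+}\frac{|\langle w(\lambda+\rho),\alpha\rangle|}{\langle\rho',\alpha\rangle}.$$
Put $\psi(s)=\log(1+|s|/N)$. Since $|\langle\rho,\alpha\rangle|\le N$, the logarithm of each product is at most
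$$\sum_{\mathcal R'_+}\psi(\langle w\lambda,\alpha\rangle)+\sum_{\mathcal R'_+}\log\frac N{\langle\rho',\alpha\rangle}.$$
The second sum is at most $CN^2q\log(e/q)$. So is the logarithm of the number of $w$, because $q\ge1/N$.

The formula $\log(1+|s|)=\int_0^\infty(1-e^{-v|s|})e^{-v}dv/v$ shows that $\psi(s-s')$ is a squared Hilbert space distance. For $N$ vectors split into groups of size at most $qN$, the sum of squared distances within the groups is at most $q$ times the sum over all pairs. This follows by comparing each group with the common centroid.

Apply this to the $N$ coordinates of $w\lambda$, counted with both signs in type $BC$. In that type, the pairs corresponding to $e_a$ and $2e_a$ contribute $O(D(\lambda)/N)=O(\Lambda/N)$. So the first sum is at most $q\sum_{\alpha>0}\psi(\langle\lambda,\alpha\rangle)+C\Lambda/N\le(q+C/N)\Lambda$. ∎

For $h=g$ we have $q\le(1+\tau)/(1+\cos\eta)$ and $U_\eta(g)\le C_\eta N^2$. Since $\tau\to0$ and $\eta$ is arbitrary, this proves (6.1) in the first case.

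### 6B. The case $\Lambda\asymp N^2$

By continuity we may assume that $g$ is regular and of finite order, at the cost of allowing $|\operatorname{tr}g|\le2N^\beta$. Let $h=gkg^{-1}k^{-1}$ with $k$ Haar distributed. Then
$$|\chi_\lambda(g)|^2=\chi_\lambda(1)\,\mathbb E\chi_\lambda(h).\tag{6.2}$$
Let $\nu$ be the law of the conjugacy class of $h$, viewed as a point of the alcove $\mathcal A=\{\vartheta:0\le\alpha(\vartheta)\le2\pi\text{ for }\alpha>0\}$.

**Lemma 6.2.** *We have $\nu=e^{-U}\nu_0$, where $\nu_0$ is a log-concave measure on $\mathcal A$.*

*Proof.* We apply Okounkov's argument [Ok] to fusion coefficients. Represent the classes of $g$ and $g^{-1}$ as $2\pi\omega/\ell$ and $2\pi\omega^*/\ell$, with $\omega$ a weight. Let $N_r(\kappa)$ be the multiplicity of $\kappa$ in the fusion product of $r\omega$ and $r\omega^*$ at level $r\ell$. Put $\vartheta_\kappa=2\pi(\kappa+\rho)/(r\ell+h^\vee)$, where $h^\vee$ is the dual Coxeter number.

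The Verlinde formula [B] says that evaluation of characters at $\vartheta_\lambda$ is a homomorphism of the fusion ring, for each $\lambda$ of level at most $r\ell$. The Weyl numerator of $\kappa$ at $\vartheta_\lambda$ is symmetric in $\kappa$ and $\lambda$. Hence, for all such $\lambda$,
$$\frac{\chi_\lambda(\vartheta_{r\omega})\,\chi_\lambda(\vartheta_{r\omega^*})}{\chi_\lambda(\vartheta_0)}=\frac{\sum_\kappa N_r(\kappa)e^{-U(\vartheta_\kappa)}\chi_\lambda(\vartheta_\kappa)}{\sum_\kappa N_r(\kappa)e^{-U(\vartheta_\kappa)}}.$$
As $r\to\infty$, the left side tends to $\mathbb E\chi_\lambda(h)$. So the normalized measures $\sum N_r(\kappa)e^{-U}\delta_{\vartheta_\kappa}$ converge to $\nu$.

By Laszlo and Sorger [LaS], $N_r(\kappa)$ is the dimension of the space of sections of a line bundle that depends multiplicatively on $(r,\kappa)$. The bundle lives on the smooth irreducible stack of quasi-parabolic bundles on $\mathbb P^1$ with three marked points. Restrict the sections to the trivial bundle and to the big cells of the three flag manifolds. This embeds them, compatibly with products, into polynomials of degree $O(r)$. Their leading exponents, together with $(r,\kappa)$, form a semigroup with exactly $N_r(\kappa)$ elements over $(r,\kappa)$.

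For such a semigroup, the points of level $r$, divided by $r$, become equidistributed in a convex body as $r\to\infty$ through multiples of a suitable integer [Ok], [KK, §1]. So the normalized measures $\sum N_r(\kappa)\delta_{\vartheta_\kappa}$ converge to a linear image $\nu_0$ of Lebesgue measure on that body. This measure is log-concave by the Brunn–Minkowski inequality.

A product of two regular classes has interior points. Hence the image of the body meets the interior of $\mathcal A$, and $\int e^{-U}d\nu_0>0$. It remains to rescale $\nu_0$. ∎

**Lemma 6.3.** *For fixed $\eta$, we have $\mathbb Ee^{U_\eta(h)}\le e^{o(N^2)}$.*

*Proof.* The mean $\bar u$ of $u_\eta$ is at most the mean of $u$, which is 0. Put $V=\sum_{\alpha>0}(u_\eta(\alpha(\vartheta))-\bar u)\ge U_\eta$ and $J=\int e^Vd\nu$. Since $U-U_\eta$ is convex on $\mathcal A$, Lemma 6.2 shows that the probability measure $\nu'=e^V\nu/J$ is log-concave.

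The matrices $g$ and $kg^{-1}k^{-1}$ are asymptotically free [CS], and their traces are $o(N)$. Hence $\operatorname{tr}h^r=o(N)$ in probability for each $r\ne0$. So there is a compact set $\mathcal B\subset\mathcal A$ with $\nu(\mathcal B)\ge\frac12$ on which the eigenvalues have discrepancy $o(1)$.

On $\mathcal B$ we have $V=o(N^2)$. The partial derivatives of $V$ there are $o(N)$, because $u_\eta'$ has bounded variation and mean zero. The coordinates on $\mathcal A$ are bounded, and so is $u_\eta''$ on $(0,2\pi)$. Therefore
$$V\le C_\eta s^2N^2+o(N^2)\qquad\text{on }\ \mathcal B_s=(1-s)\mathcal B+s\mathcal A.$$
Log-concavity gives $\nu'(\mathcal B)^{1-s}\le\nu'(\mathcal B_s)$, and so
$$\big(e^{-o(N^2)}/J\big)^{1-s}\le e^{C_\eta s^2N^2+o(N^2)}/J.$$
Thus $\log J\le C_\eta sN^2+o(N^2)$ for every fixed $s\in(0,1)$. ∎

Fix $s>0$. We claim that for small $\eta$ and large $N$, every $h$ satisfies $|\chi_\lambda(h)|\le e^{U_\eta(h)+sN^2}$. If $q$ is below a small constant $q_0$, this is Lemma 6.1. Otherwise $U_\eta(h)\ge(cq_0^2u(2\eta)-C)N^2\ge\Lambda$, and the trivial bound suffices.

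Now (6.2) and Lemma 6.3 give $2\log|\chi_\lambda(g)|\le\Lambda+sN^2+o(N^2)$. This proves (6.1) in the second case.

### 6C. The case $\Lambda=o(N^2)$

*Step 1: hooks.* Put $b(p)=\log\binom{N+p}p$ and $b'(q)=\log\binom Nq$. Define
$$\mathsf h(p)=\inf_{0<s<1}s^{-p}\max_{|v|=s}|\det(1-vg)|^{-1},\qquad\mathsf e(q)=\inf_{s>0}s^{-q}\max_{|v|=s}|\det(1+vg)|.$$
These numbers are unchanged under $g\mapsto g^{-1}$, and $\mathsf e(q)=\mathsf e(N-q)$. In terms of complete and elementary symmetric functions, the hook character is
$$s_{(p,1^q)}=\sum_{i=0}^q(-1)^ih_{p+i}e_{q-i}=\sum_{i=1}^p(-1)^{i-1}h_{p-i}e_{q+i}.$$
Apply Cauchy's estimate to the first or the second sum, according to which of the two radii is larger. This gives $|s_{(p,1^q)}(g)|\le(p+q)\,\mathsf h(p)\,\mathsf e(q)$.

For $|v|=s$, the quantity $\log|1\pm vz_a|$ is a concave function of $\operatorname{Re}vz_a\in[-s,s]$. Comparing it with a chord and with a tangent, we get
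$$-\log|\det(1-vg)|\le-\tfrac N2\log(1-s^2)-|\operatorname{tr}g|\log(1-s),$$
$$\log|\det(1+vg)|\le\tfrac N2\log(1+s^2)+|\operatorname{tr}g|\,s.$$

If $p\ge N^\beta$, the choice $s^2=p/(N+p)$ gives $\log\mathsf h(p)\le(\frac12+o(1))b(p)$. If $p<N^\beta$, the choice $s=\min(\sqrt{p/N},\,p/N^\beta)$ gives $\log\mathsf h(p)\le p\log(1/s)+O(p)$, while $b(p)\sim p\log(N/p)$. For $q\le N/2$ the same choices work, with $s^2=q/(N-q)$ in the first range. Consequently, for $p\ge N^{\delta/4}$ and $N^{\delta/4}\le q\le N/2$,
$$\log\mathsf h(p)\le(\beta_1+o(1))\,b(p),\qquad\log\mathsf e(q)\le(\beta_1+o(1))\,b'(q).\tag{6.3}$$
For smaller $p$ and $q$ we use the bounds $Cp\log N$ and $Cq\log N$.

*Step 2: the characters of $SU(N)$.* Put $l_a=\lambda_a+N-a$ and $I=\{0,\dots,N-1\}$. Let $a_1,\dots,a_r$ be the entries of $l$ outside $I$, and let $b_1,\dots,b_r$ be the elements of $I$ missing from $l$. Let $p_i$ and $q_i$ be their distances from the nearer end of $I$. Our normalization of $\lambda$ allows us to pair them so that $|a_i-b_i|=p_i+q_i$.

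Put $S=\sum(b(p_i)+b'(q_i))$. Each value occurs at most twice among the $p_i$, and at most twice among the $q_i$. By (2.1), $r^2\le CD(\lambda)=o(N^2)$. Therefore
$$S\ge cN^\delta,\qquad S\ge cr^2\log(N/r),\qquad r^2=o(S),\qquad\sum_i\log(N+p_i)=o(S).\tag{6.4}$$

Reduce $z^{a_i}$ modulo the characteristic polynomial of $g$, and let $c_{ij}$ be the coefficient of $z^{b_j}$ in the remainder. Weyl's formula gives the Giambelli identity $\chi_\lambda(g)=\pm\det[c_{ij}]$. By Cramer's rule, $c_{ij}=\pm s_{(p_i,1^q)}(g^{\pm1})$, with $q=q_j$ or $q=N-1-q_j$. Expand the determinant and apply (6.3). The small $p_i$ and $q_i$ contribute $O(N^{\delta/2}\log N)$, and the other losses are covered by (6.4). Thus
$$\log|\det[c_{ij}]|\le(\beta_1+o(1))\,S.\tag{6.5}$$

*Step 3: the degrees for $SU(N)$.* With $\omega(s)=\prod_{b\in I}(s-b)$, Weyl's dimension formula reads
$$\chi_\lambda(1)=\prod_i\frac{|\omega(a_i)|}{|\omega'(b_i)|\,|a_i-b_i|}\ \prod_{i<j}\frac{|a_i-a_j|\,|b_i-b_j|}{|a_i-b_j|\,|a_j-b_i|}.\tag{6.6}$$
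Here $|\omega(a_i)/\omega'(b_i)|=N\binom{N+p_i-1}N\binom{N-1}{q_i}$. So the first product is $e^{S+o(S)}$.

Put $t_j=p_j+q_j$. Then $|a_i-b_j|\le|a_i-a_j|+t_j$ and $|a_j-b_i|\le|b_i-b_j|+t_j$. The $a_i$ are distinct integers, and so are the $b_i$. Hence the second product is at least $\prod_j\binom{t_j+r}r^{-4}$. Furthermore,
$$\sum_j\log\binom{t_j+r}r\le r^2+\sum_j\sqrt{r\min(t_j,N)}+r\sum_j\log\Big(1+\frac{t_j}N\Big)\le r^2+Cr\sqrt S+\frac{CrS}N=o(S).$$
So $\Lambda\ge(1-o(1))S$. Together with (6.5), this proves (6.1) for $SU(N)$.

*Step 4: the other groups.* Put $l=\lambda+\rho$ and $A_l^\pm=\det[z_j^{l_a}\pm z_j^{-l_a}]$, and let $A_\rho$ be the Weyl denominator. The character is a combination, with bounded coefficients, of one or two ratios $A^\pm_l/A_\rho$. Fix a ratio that is not identically zero.

Take the least $s\in\{0,\frac12,1\}$ for which $\lambda-(s^n)$ is integral and $A^\pm_{l^0}\not\equiv0$, where $l^0=\rho+(s^n)$. Up to a constant, $A^\pm_{l^0}/A_\rho$ equals, respectively,
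$$1,\qquad\prod_j(z_j^{1/2}\pm z_j^{-1/2}),\qquad\prod_j(z_j-z_j^{-1}).$$
By the inequality of the means, its modulus is at most $C(2+o(1))^{sn}$. On the other hand, $\chi_{(s^n)}(1)\ge(4-o(1))^{sn}$.

Define $a_i$ and $b_i$ by comparing $l$ with $l^0$. Let $p_i$ and $q_i$ be their distances from $l_1^0$, and define $S$ as before. Then $A_l^\pm/A_{l^0}^\pm$ is again an $r\times r$ determinant. Up to factors 2, its entries are the coefficients of $z^{b_j}$ in the remainder of $z^{a_i}\pm z^{-a_i}$ modulo $\prod(z-z_j)(z-z_j^{-1})$. The remainder is taken with exponents between $-l_1^0$ and $l_1^0$. For $A^-$ with integral exponents, we include an additional factor $z-1$ in the modulus.

Each entry is thus a sum of two hook characters as in Step 2. The size and trace of the matrix, and the arms and legs of the hooks, change by $O(1)$. So (6.5) holds, now with error $o(S+sn)$.

Finally, $\chi_\lambda(1)/\chi_{(s^n)}(1)$ is at least the ratio of the Vandermonde determinants in the $l_a^2$ and in the $(l_a^0)^2$. This ratio is given by (6.6) in the squared variables. The $i$th factor of the first product is again $e^{b(p_i)+b'(q_i)}(N+p_i)^{O(1)}$. The new factors in the second product are estimated as in Step 3, using $a_i+b_j\le a_i+a_j$ and $a_j+b_i=b_i+b_j+t_j$. Hence
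$$\log|A_l^\pm/A_\rho|\le(\beta_1+o(1))(S+sn\log4),\qquad\Lambda\ge(1-o(1))(S+sn\log4).$$
This proves (6.1) and completes the proof of Theorem 1.2. ∎
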